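\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}

\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\eps{\varepsilon}

\title{The upper tail of the critical two-dimensional stochastic heat
flow\footnote{2020 MS Classification: 60H15, 60F10, 47D08. Keywords:
stochastic heat flow, Schr\"odinger perturbation, large deviations.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the mass $Z$ given to a test function by the critical
two-dimensional stochastic heat flow satisfies
$\log\PP(Z\ge z)\sim-\kappa\log z\,\log\log z$, where $4\pi\kappa$ is the
sharp constant in the Ladyzhenskaya inequality.

This is a special case of a large deviation estimate which is uniform in time
and has a power-saving error. Its rate function is dual to the Lyapunov
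exponents, which we show to exist for all positive orders.

As an application we find the almost sure height of the peaks of the flow.
\end{abstract}

\section{Main results and overview}\label{sec:intro}

Let $g_t(x)=(2\pi t)^{-1}e^{-|x|^2/(2t)}$ be the Gaussian kernel on $\RR^2$.
We perturb it by a random time-dependent potential. Let $\xi$ be white noise on
$\RR\times\RR^2$, and let $\xi_\ell$ be its convolution in space with
$\ell^2\vartheta(\ell\,\cdot)$, where $\vartheta$ is a smooth compactly
supported probability density. Let $Z^\ell_{u,t}(x,y)$ be the fundamental
solution of the It\^o equation
$$
\partial_tZ=\tfrac12\Delta Z+\sqrt{\beta_\ell}\,\xi_\ell Z,\qquad
\beta_\ell=\frac{2\pi}{\log\ell}+\frac{b}{\log^2\ell}\,.
$$
As $\ell\to\infty$, these random transition densities converge in law to random
measures $Z_{u,t}(dx,dy)$, called the \emph{critical stochastic heat flow}. The
flow was constructed from directed polymers by Caravenna, Sun and Zygouras
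\cite{CSZ}, and the convergence used here is due to Tsai \cite{T}. Its law
depends on $b$ and $\vartheta$ through one parameter $\theta\in\RR$, see
(\ref{eq:j}), which we keep fixed.

Consider continuous functions $\varphi,\psi\ge0$ on $\RR^2$, neither
identically zero, such that $\varphi$ has compact support and $\psi$ is
bounded. We put
$$
Z_t(\varphi,\psi)=\int\varphi(x)\psi(y)Z_{0,t}(dx,dy),\qquad
\kappa=\frac1{4\pi}\inf_{0\ne f\in H^1(\RR^2)}
\frac{\|\nabla f\|_2^2\|f\|_2^2}{\|f\|_4^4}\approx0.466\,.
$$

\begin{thm}\label{th:1}
For every $t>0$,
$$
\lim_{s\to\infty}\frac{\log\PP\big(Z_t(\varphi,\psi)\ge e^s\big)}{s\log s}
=-\kappa\,.
$$
\end{thm}

The problem of the upper tail was taken up by Ganguly and Nam \cite{GN}. For
$\psi=1$ they placed this probability between
$\exp(-s^{(\log s)^{1+o(1)}})$ and $\exp(-cs\sqrt{\log s})$. Li and Wang
\cite{LW} have since given near-optimal bounds for the tail and for the
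associated Bose gas. A weak-noise study of the large deviations appears in
\cite{WN}, and moments of real order are estimated, mainly on small balls, in
\cite{BTZ,LX}. To our knowledge, neither the limit in Theorem~\ref{th:1} nor
the existence of a rate function has been proved before. In dimension one the
corresponding questions are treated in \cite{CG,DT}.

The constant $\kappa$ comes from quantum mechanics. By Gu, Quastel and Tsai
\cite{GQT}, the $N$-th moments of the flow are governed by a self-adjoint
operator $H_N$ on $L^2(\RR^{2N})$. It is the Hamiltonian of $N$ particles with
point interactions of \cite{DFT}; see \cite{GH} for the identification. Let
$E_N=-\inf\operatorname{spec}H_N$, so that $E_2=e^\theta$. Since $e^{-tH_N}$
preserves positivity, $E_N$ does not change if we restrict $H_N$ to symmetric
functions. Frank and Seiringer \cite{FS} recently confirmed predictions of
Rajeev \cite{R} and of Hammer and Son \cite{HS} by proving that
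\begin{equation}\label{eq:FS}
\lim_{N\to\infty}\frac1N\log\frac{E_N}{E_2}=\frac1\kappa\approx\log8.567\,.
\end{equation}
We take (\ref{eq:FS}) as known. The upper bound for the probability in
Theorem~\ref{th:1} follows from it quickly by Markov's inequality. The lower
bound does not follow from the growth of moments. For example, a law with atoms
of mass $\exp(-\kappa s\log s)$ at the points $e^s$, $s=2,4,8,\dots$, has
$\log\log\EE Z^N\sim N/\kappa$, and the limit in Theorem~\ref{th:1} does not
exist for it. Our main result rules out such irregularities with much greater
precision.

\begin{thm}\label{th:2}
There is a convex function $\gamma:(0,\infty)\to\RR$, depending only on
$\theta$, with $\gamma(1)=0$ and $\gamma(N)=E_N$ for $N=2,3,\dots$, such that
$$
I(v)=\sup_{h>0}\,[hv-\gamma(h)],\qquad v\in\RR,
$$
is finite, $I(v)\sim\kappa v\log v$ as $v\to\infty$, and the following holds.

{\rm(a)} For all $h>0$ and $v\in\RR$,
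$$
\lim_{t\to\infty}\frac{\log\EE Z_t(\varphi,\psi)^h}{t}=\gamma(h),\qquad
\lim_{t\to\infty}\frac{\log\PP(Z_t(\varphi,\psi)\ge e^{vt})}{t}=-I(v)\,.
$$

{\rm(b)} For all $t_0,\eps>0$ there are $v_0,C<\infty$ such that
$$
\big|\log\PP\big(Z_t(\varphi,\psi)\ge e^s\big)+tI(s/t)\big|\le Cs^{2/3+\eps},
\qquad t\ge t_0,\quad s\ge v_0t\,.
$$
\end{thm}

Our method comes from Bogdan, Hansen and Jakubowski \cite{BHJ}. They measure a
Schr\"odinger perturbation against the unperturbed kernel, uniformly in both
endpoints. A relative bound $\eta<1$ on short time intervals controls the
perturbation series there. The Chapman--Kolmogorov equation makes such bounds
subadditive, and so carries them to all times.

The flow is a singular measure, so we apply the first half of this scheme to
its moments. The series for $e^{-tH_N}$ has relative bound $1/2$ on short
intervals, once the endpoints are given a weight with an arbitrarily weak
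singularity. We then cut time into long \emph{blocks}, separated by short
\emph{gaps}. Given the blocks, the flow in each gap can be replaced by the
Gaussian kernel, in both directions, at a small cost. This gives the second
half of the scheme: an approximate subadditivity of the logarithmic tail, and a
converse inequality for moments of real order.

Some ingredients are familiar. Singular weights in heat kernel bounds appear in
\cite{MS}, and Schur tests for point interactions in \cite{DFT,GQT}.
Subadditivity is the classical route to upper tail rate functions of lattice
polymers, see, e.g., \cite{GS}. On a lattice two blocks can be joined at a
single point, which is impossible here.

We estimate the perturbation series in Section~\ref{sec:series} and introduce
blocks and gaps in Section~\ref{sec:blocks}. Section~\ref{sec:below} contains
the subadditivity and the proof of Theorem~\ref{th:2}(a).
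Section~\ref{sec:above} contains the converse inequality and completes the
proofs of both theorems. The peaks of the flow are studied in
Section~\ref{sec:peaks}, and Section~\ref{sec:fd} collects some comments.
Constants $C,c>0$ may change from line to line and depend only on $\theta$,
unless we indicate otherwise.

\section{Perturbation series for the moments}\label{sec:series}

Besides (\ref{eq:FS}), we use two known facts.

(F1) \cite{T} For any finite family of time intervals, the measures
$Z^\ell_{u,t}(x,y)\,dx\,dy$ converge jointly in law, in the vague topology, to
$Z_{u,t}(dx,dy)$. In particular, the flows over non-overlapping intervals are
independent, and their laws depend only on the lengths of the intervals.

(F2) \cite{GQT} For $N\ge2$, $\EE\prod_{i=1}^NZ^\ell_{0,t}(x_i,y_i)$ is the
kernel of a semigroup $Q^\ell_t$ on $L^2(\RR^{2N})$. As $\ell\to\infty$,
$Q_t^\ell$ converges strongly to $Q_t=e^{-tH_N}$, whose kernel is the series
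described below. By uniform integrability,
$$
\EE Z_{0,t}(dx,dy)=g_t(y-x)\,dx\,dy,\qquad
\EE Z_{0,t}^{\otimes N}(dx,dy)=Q_t(x,y)\,dx\,dy\,.
$$

For $x=(x_1,\dots,x_N)\in\RR^{2N}$ let $\bar x$ be the mean of the $x_i$, and
let $P_u(x,y)=\prod_ig_u(y_i-x_i)$. For a pair of indices $\sigma=\{i,k\}$ we
write $x_\sigma=x_i-x_k$ (the sign will not matter) and
$D_\sigma=\{x:x_\sigma=0\}$. On $D_\sigma$ we use the Lebesgue measure in the
coordinates $x_i$ and $x_l$, $l\notin\sigma$, and the transition density
$$
P^\sigma_u(z,z')=g_{u/2}(z_i'-z_i)\prod_{l\notin\sigma}g_u(z'_l-z_l)\,.
$$
Let
\begin{equation}\label{eq:j}
j(u)=\int_0^\infty\frac{u^{p-1}e^{\theta p}}{\Gamma(p)}\,dp,\qquad u>0\,.
\end{equation}
Then $Q_t=\sum_{n\ge0}q_n$, where $q_0=P_t$ and
\begin{equation}\label{eq:series}
q_n(x,y)=\sum\int P_{u_0}(x,z_1)\prod_{k=1}^n
4\pi j(u_k')P^{\sigma_k}_{u_k'}(z_k,z_k')\,P_{u_k}(z_k',z_{k+1})\,.
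\end{equation}
Here $z_{n+1}=y$, and the sum is over pairs $\sigma_1,\dots,\sigma_n$ with
$\sigma_k\ne\sigma_{k+1}$. The integral is over $z_k,z_k'\in D_{\sigma_k}$ and
over positive times $u_0,u_1',u_1,\dots,u_n',u_n$ with sum $t$.

For $0<a\le1/2$ we define
$$
\delta(N,a)=\exp\big(-|\theta|-22N^2/a\big),
$$
$$
w(x)=1+\sum_\sigma|x_\sigma|^{-a},\qquad
w_\sigma(x)=1+\sum_{\sigma'\ne\sigma}|x_{\sigma'}|^{-a}\,.
$$
Let $\delta=\delta(N,a)$. For $f\ge0$ on $D_\sigma$ and $x\in\RR^{2N}$ put
$$
K_\sigma f(x)=\int_0^\delta\!\!\int_0^\delta\!\!\int_{D_\sigma}\!\int_{D_\sigma}
P_u(x,z)\,4\pi j(u')P^\sigma_{u'}(z,z')f(z')\,dz'\,dz\,du'\,du\,.
$$
The next lemma replaces the relative smallness condition of \cite{BHJ}.

\begin{lem}\label{lem:small}
$K_\sigma w_\sigma(x)\le\frac12|x_\sigma|^{-a}$ for all $x\in\RR^{2N}$.
\end{lem}

\begin{proof}
For $z\in D_\sigma$ we have
$P_u(x,z)=g_{2u}(x_\sigma)P_u^\sigma(\pi_\sigma x,z)$, where $\pi_\sigma$ is
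the orthogonal projection on $D_\sigma$. If $\sigma'\ne\sigma$, then under
$P^\sigma_{u+u'}$ the difference $z'_{\sigma'}$ is an isotropic planar Gaussian
vector whose coordinates have variance at least $u$. The mean of
$|z'_{\sigma'}|^{-a}$ is largest when the vector is centered, so it is at most
$(2u)^{-a/2}\Gamma(1-a/2)\le2u^{-a/2}$. Thus
$P^\sigma_{u+u'}w_\sigma\le N^2u^{-a/2}$ for $u\le1$. Next,
\begin{equation}\label{eq:int}
\int_0^\infty4\pi g_{2u}(x_\sigma)u^{-a/2}\,du
=2^a\Gamma(a/2)|x_\sigma|^{-a}\le\frac4a\,|x_\sigma|^{-a}\,.
\end{equation}
Finally,
$$
\int_0^\delta j(u)\,du\le e\int_0^\infty e^{-u/\delta}j(u)\,du
=\frac e{\log(1/\delta)-\theta}\le\frac{ea}{22N^2}\,.
$$
We multiply the three bounds and note that $4e/22<1/2$.
\end{proof}

\begin{thm}\label{th:kernel}
If $N\ge2$, $0<a\le1/2$ and $0<t\le\delta(N,a)$, then
$$
Q_t(x,y)\le e^{CN^2}a^{-2}t^{-N}w(x)w(y)
\exp\Big(-\frac{N|\bar y-\bar x|^2}{2t}\Big),\qquad x,y\in\RR^{2N}.
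$$
\end{thm}

\begin{proof}
Let $A_0=w$ and $A_k=\sum K_{\sigma_1}\cdots K_{\sigma_k}w_{\sigma_k}$, with
consecutive pairs distinct. By Lemma~\ref{lem:small},
$\sum_\sigma K_\sigma w_\sigma\le w/2$, and
$\sum_{\sigma\ne\sigma'}K_\sigma w_\sigma\le w_{\sigma'}/2$ on $D_{\sigma'}$.
By induction, $A_k\le2^{-k}w$.

One of the $2n+1$ times in (\ref{eq:series}) is at least $t/(2n+1)$. We bound
the kernel that carries this time by a constant, and let the other $2n$ times
range freely over $(0,\delta)$. The integral then splits into two factors.
Since all the kernels are symmetric, the second factor can be read starting
from $y$.

If the long time is $u_k$, we use $P_u\le u^{-N}$. As $w_\sigma\ge1$, the two
factors are at most $A_k(x)$ and $A_{n-k}(y)$.

Suppose that the long time is $u_k'$. Since $1/\Gamma\le2$ on $(0,\infty)$, we
have $uj(u)\le2/(\log(1/u)-\theta)\le1/4$ for $u\le\delta$. Also
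$P^\sigma_u\le2(2\pi u)^{1-N}$, and so $4\pi j(u)P_u^\sigma\le u^{-N}$. By
(\ref{eq:int}),
$$
\int_0^\delta\int_{D_\sigma}P_u(z,z')\,dz'\,du
=\int_0^\delta g_{2u}(z_\sigma)\,du\le a^{-1}|z_\sigma|^{-a}\,.
$$
Summing over $\sigma_k$ in each factor separately, we bound the factors by
$A_{k-1}(x)/a$ and $A_{n-k}(y)/a$.

Altogether, $q_n(x,y)\le2a^{-2}t^{-N}(2n+1)^{N+1}2^{-n}w(x)w(y)$. Summation
over $n$ gives the estimate without the exponential factor.

Each of the kernels $P_u$, $P^\sigma_u$ is $g_{u/N}$ of the increment of the
mean, times a function of the differences of coordinates. By the
Chapman--Kolmogorov equation for $g$, the same is true of $q_n$, with $u=t$.
Therefore $Q_t(x,y)=e^{-N|\bar y-\bar x|^2/(2t)}Q_t(x,\tilde y)$, where
$\tilde y_i=y_i-\bar y+\bar x$. It remains to note that $w(\tilde y)=w(y)$.
\end{proof}

\begin{cor}\label{cor:two}
Let $N=2$ and $a=1/2$. For every $t>0$,
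$$
Q_t(x,y)\le C(1+t^{-2})e^{tE_2}w(x)w(y)\quad\mbox{a.e.}
$$
\end{cor}

\begin{proof}
Let $\delta=\delta(2,1/2)$. We only need to consider $t>\delta$. By
Theorem~\ref{th:kernel},
$\|Q_{\delta/2}f\|_2^2=\langle f,Q_\delta f\rangle\le C\|fw\|_1^2$. Hence
$|\langle f,Q_tf'\rangle|\le Ce^{(t-\delta)E_2}\|fw\|_1\|f'w\|_1$.
\end{proof}

\section{Blocks and gaps}\label{sec:blocks}

As in \cite{BHJ}, we divide by the unperturbed kernel:
$$
\zeta_t(dx,dy)=Z_{0,t}(dx,dy)/g_t(y-x)\,.
$$
By the Feynman--Kac formula, $Z^\ell_{0,t}(x,y)/g_t(y-x)$ is the expectation of
an exponential functional of $\xi_\ell$ along the Brownian bridge from $x$ to
$y$. The law of the noise is invariant under the shears
$(u,z)\mapsto(u,z+z_1+uz_2)$. By (F1), \emph{the law of $\zeta_t$ is invariant
under all translations of $\RR^2\times\RR^2$}. Let $B_r=[-r/2,r/2)^2$ and
$$
Y_t=\zeta_t(B_1\times B_1),\qquad J_t(s)=-\log\PP(Y_t\ge e^s),\qquad
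\Lambda_t(h)=\log\EE Y_t^h\,.
$$
The function $J_t$ is nonnegative and nondecreasing, and $\Lambda_t$ is convex.
Since $\EE Y_t=1$, $\Lambda_t$ is nonnegative and nondecreasing on
$[1,\infty)$. Markov's inequality reads
\begin{equation}\label{eq:markov}
hs-J_t(s)\le\Lambda_t(h),\qquad h>0,\ s\in\RR\,.
\end{equation}
For $r\le1$ the cube $B_1\times B_1$ is covered by $n_r=\lceil1/r\rceil^4$
translates of $B_r\times B_r$, and so
\begin{equation}\label{eq:cover}
\PP\big(\zeta_t(B_r\times B_r)\ge e^s/n_r\big)\ge e^{-J_t(s)}/n_r\,.
\end{equation}
We also note that
\begin{equation}\label{eq:glow}
g_t(y-x)\ge(2\pi et)^{-1},\qquad x,y\in B_r,\quad r^2\le t\,.
\end{equation}

\begin{lem}\label{lem:first}
For $t>0$ and $N\ge2$,
$$
\Lambda_t(N)\le tE_N+N\log(C(1+t)),\qquad J_t(-1)\le C(1+t)\,.
$$
\end{lem}

\begin{proof}
Let $r=\min(1,\sqrt t)$. By (F2),
$\EE Z_{0,t}(B_r\times B_r)^N\le r^{2N}e^{tE_N}$. By Minkowski's inequality and
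(\ref{eq:glow}), $\|Y_t\|_N\le2\pi et\,n_rr^2e^{tE_N/N}$, which gives the first
bound. The second follows from the Paley--Zygmund inequality
$\PP(Y_t\ge1/2)\ge1/(4\EE Y_t^2)$.
\end{proof}

The choice of the test functions matters little.

\begin{lem}\label{lem:test}
Let $t\ge t_0>0$, $s\in\RR$, $h>0$ and $\rho=(2+t+|s|)^2$. With constants that
depend also on $\varphi,\psi,t_0$,
$$
c\,\PP(Y_t\ge C\rho e^s)\le\PP(Z_t(\varphi,\psi)\ge e^s)
\le C\rho^2\,\PP(Y_t\ge c\rho^{-2}e^s)+Ce^{-\rho},
$$
$$
\big|\log\EE Z_t(\varphi,\psi)^h-\Lambda_t(h)\big|\le C_h\log(2+t)\,.
$$
\end{lem}

\begin{proof}
There are $r\le1$ and a translate $A$ of $B_r\times B_r$ such that
$Z_t(\varphi,\psi)\ge(c/t)\zeta_t(A)$. The lower bounds follow from
(\ref{eq:cover}) and from $\EE Y_t^h\le n_r^{1+h}\EE\zeta_t(A)^h$.

The part of $Z_t(\varphi,\psi)$ coming from $|y|\le\rho$ is at most $C$ times a
sum of at most $C\rho^2$ variables distributed as $Y_t$. The remaining part has
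mean at most $Ce^{-\rho^2/(4t)}\le Ce^{s-\rho}$. The union bound and Markov's
inequality give the upper bound for the probability.

Finally, tile $\RR^4$ by unit cubes and let $c_i$ be the supremum of
$\varphi(x)g_t(y-x)\psi(y)$ on the $i$-th cube. Then
$Z_t(\varphi,\psi)\le\sum c_iY^{(i)}$, where each $Y^{(i)}$ is distributed as
$Y_t$, and $\sum c_i^{\min(h,1)}\le C_h(2+t)$. We use Minkowski's inequality if
$h\ge1$, and the subadditivity of $z\mapsto z^h$ if $h<1$.
\end{proof}

Let $\zeta$ be the restriction of $\zeta_\tau$ to a translate of
$B_r\times B_r$. Let $m$ be its mass, and let
$$
R=\int\big(|x-x'|^{-1}+|y-y'|^{-1}\big)\zeta(dx,dy)\zeta(dx',dy'),
$$
$$
M=\int w(x)w(y)\,\zeta^{\otimes N}(dx,dy)\,.
$$
The law of $(m,R,M)$ does not depend on the translate. The weights enter our
estimates only through $M$. The point of the next lemma is that they cost only
a small power of the energy $R$.

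\begin{lem}\label{lem:energy}
If $r\le\min(1/2,\sqrt\tau)$, $N\ge2$ and $0<a\le1/2$, then
$\EE R\le e^{C(1+\tau)}$. Moreover, $M\le N^4m^N(R/m^2)^{2a}$ when $m>0$.
\end{lem}

\begin{proof}
The function $|z|^{-3/2}$ is locally integrable on $\RR^2$. Thus
Corollary~\ref{cor:two} and (\ref{eq:glow}) give
$\EE R\le C\tau^2(1+\tau^{-2})e^{\tau E_2}$. On the domain of integration in
$M$ we have $|x_\sigma|,|y_\sigma|\le1$. Therefore $w(x)w(y)$ is at most $N^4$
times the average of $(|x_\sigma|^{-2a}+|y_{\sigma'}|^{-2a})/2$ over all
$\sigma,\sigma'$. We apply Jensen's inequality to the probability measure
$(\zeta/m)^{\otimes2}$ and the concave function $z^{2a}$.
\end{proof}

Let $t=\tau_1+\dots+\tau_n+(n-1)\delta$. We divide $[0,t]$ into consecutive
blocks of lengths $\tau_1,\dots,\tau_n$, separated by gaps of length $\delta$.
Let $Z_i$ be the flow over the $i$-th block. For $0<\nu\le\delta/4$ let $Z_i'$
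be the flow over the $i$-th gap, shortened by $\nu$ at both ends, and let
$$
G_i(y,x)=\int g_\nu(y'-y)Z_i'(dy',dx')g_\nu(x-x')\,.
$$
All the $Z_i$ and $G_i$ are independent, and $\EE G_i(y,x)=g_\delta(x-y)$. For
$\varphi,\psi$ with compact support we define
$$
X_\nu=\int\varphi(x_1)Z_1(dx_1,dy_1)G_1(y_1,x_2)Z_2(dx_2,dy_2)\cdots
Z_n(dx_n,dy_n)\psi(y_n)\,.
$$
The first statement below is a form of the Chapman--Kolmogorov equation for the
flow, cf. \cite{CM,T}. We include its proof.

\begin{lem}\label{lem:CK}
$X_\nu\to Z_t(\varphi,\psi)$ in $L^2$ as $\nu\to0$. If $\delta=\delta(N,a)$,
then for all $x,y\in\RR^{2N}$,
\begin{equation}\label{eq:gap}
\EE\prod_{k=1}^NG_i(y_k,x_k)\le e^{CN^2}a^{-2}\delta^{-N}w(y)w(x)
\exp\Big(-\frac{N|\bar x-\bar y|^2}{2\delta}\Big).
\end{equation}
\end{lem}

\begin{proof}
Define $X_\nu^\ell$ in the same way from $Z^\ell$. It is the conditional
expectation of $Z^\ell_t(\varphi,\psi)$ given the noise outside the $2(n-1)$
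removed intervals. So, with two-particle semigroups,
$$
\EE\big(Z^\ell_t(\varphi,\psi)-X^\ell_\nu\big)^2=
\big\langle\varphi^{\otimes2},\big(Q_t^\ell-Q^\ell_{\tau_1}P_\nu
Q^\ell_{\delta-2\nu}P_\nu Q^\ell_{\tau_2}\cdots Q^\ell_{\tau_n}\big)
\psi^{\otimes2}\big\rangle .
$$
Cutting off the integrand of $X_\nu^\ell$ outside a large ball produces an
error whose mean is small and independent of $\ell$. By (F1), the pair
$(Z_t^\ell(\varphi,\psi),X_\nu^\ell)$ therefore converges in law to
$(Z_t(\varphi,\psi),X_\nu)$. By Fatou's lemma and (F2),
$\EE(Z_t(\varphi,\psi)-X_\nu)^2$ is at most the right-hand side with $Q$ in
place of $Q^\ell$. This tends to $0$ with $\nu$, by strong continuity.

The left-hand side of (\ref{eq:gap}) is $P_\nu Q_{\delta-2\nu}P_\nu(y,x)$, and
we apply Theorem~\ref{th:kernel}. Under $P_\nu$ the mean is independent of the
differences. The convolution in the mean gives the exponential factor, and the
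convolution in the differences gives $P_\nu w\le Cw$. Indeed, for a centered
isotropic planar Gaussian vector $V$ we have
$\EE|z+V|^{-a}\le(\EE|z+V|^{-1})^a\le C|z|^{-a}$, because the density of $V$
is at most $C|z|^{-2}$ on the disc $|z+V|\le|z|/2$.
\end{proof}

\section{Estimate from below}\label{sec:below}

We bound the probability of a large value from below by prescribing the values
of the blocks. The result is the counterpart of the subadditivity lemma of
\cite{BHJ}.

\begin{lem}\label{lem:sub}
There is $C_0$ with the following property. Let $0<a\le1/4$,
$\delta=\delta(2,a)$ and
$$
d(\tau,s)=C_0\big[a^{-1}+a(\tau+|s|+J_\tau(s))\big]\,.
$$
If $\tau_1,\dots,\tau_n\ge\delta$, $t=\sum\tau_i+(n-1)\delta$, and the numbers
$d_i=d(\tau_i,s_i)$ are finite, then
$$
J_t\Big(\sum_{i=1}^n(s_i-d_i)\Big)\le\sum_{i=1}^n\big(J_{\tau_i}(s_i)+d_i\big)\,.
$$
\end{lem}

\begin{proof}
Let $r=\sqrt\delta$, so that $n_r\le e^{C/a}$. Let $\zeta^{(i)}$ be the
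restriction of $Z_i/g_{\tau_i}$ to $B_r\times B_r$. We define $m_i,R_i,M_i$ for
this measure, with $N=2$. Put $p_i=e^{-J_{\tau_i}(s_i)}/n_r$. By
(\ref{eq:cover}) and Markov's inequality, the event
$$
\Omega_i=\{m_i\ge e^{s_i}/n_r,\ R_i\le2\,\EE R_i/p_i\}
$$
has probability at least $p_i/2$. By Lemma~\ref{lem:energy}, on $\Omega_i$ we
have
\begin{equation}\label{eq:Mi}
\log(M_i/m_i^2)\le C+Ca\big(\tau_i+|s_i|+J_{\tau_i}(s_i)\big)\,.
\end{equation}
Consider
$$
X=\int\zeta^{(1)}(dx_1,dy_1)G_1(y_1,x_2)\zeta^{(2)}(dx_2,dy_2)\cdots
\zeta^{(n)}(dx_n,dy_n)\,.
$$
Let $\mathcal F$ be generated by $Z_1,\dots,Z_n$. By (\ref{eq:glow}),
(\ref{eq:gap}) and $w\ge1$,
$$
\EE(X\,|\,\mathcal F)\ge(2\pi e\delta)^{1-n}\prod m_i,\qquad
\EE(X^2\,|\,\mathcal F)\le(Ca^{-2}\delta^{-2})^{n-1}\prod M_i\,.
$$
Since $2\pi e\delta\le1$, the Paley--Zygmund inequality gives, on
$\bigcap\Omega_i$,
$$
\PP\Big(X\ge\frac12\prod m_i\,\Big|\,\mathcal F\Big)
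\ge\frac14(ca^2)^{n-1}\prod\frac{m_i^2}{M_i}\,.
$$
Choose a continuous $\varphi=\psi$ with $1_{B_r}\le\varphi\le1_{B_1}$. Then
$X_\nu\ge X\prod(2\pi e\tau_i)^{-1}$ by (\ref{eq:glow}). The events $\Omega_i$
are independent, so (\ref{eq:Mi}) shows that, if $C_0$ is large enough,
$$
\PP\Big(X_\nu\ge\frac12\prod\frac{e^{s_i}}{2\pi e\tau_in_r}\Big)
\ge\prod e^{-J_{\tau_i}(s_i)-d_i}\,.
$$
Neither the threshold nor the right-hand side depends on $\nu$. By
Lemma~\ref{lem:CK}, the same inequality holds for $Z_t(\varphi,\varphi)$.
Finally, $Y_t\ge2\pi t\,Z_t(\varphi,\varphi)\ge\delta Z_t(\varphi,\varphi)$,
$\log(1/\delta)\le C/a$ and $\log\tau_i\le a^{-1}+a\tau_i$. Increasing $C_0$,
we obtain the result.
\end{proof}

For the moment we define
$$
\gamma(h)=\limsup_{t\to\infty}\Lambda_t(h)/t,\qquad
\bar I(v)=\limsup_{t\to\infty}J_t(vt)/t\,.
$$
The function $\bar I$ is nonnegative and nondecreasing.

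\begin{cor}\label{cor:iter}
In the notation of Lemma~\ref{lem:sub}, let $\tau\ge\delta$ and
$d=d(\tau,s)<\infty$. Then
$$
\bar I(v)\le\frac{J_\tau(s)+d}{\tau+\delta}\qquad\mbox{for }\
v<\frac{s-d}{\tau+\delta}\,.
$$
\end{cor}

\begin{proof}
For large $t$ write $t=n(\tau+\delta)+\tau'$ with
$\tau\le\tau'<2\tau+\delta$. We use Lemma~\ref{lem:sub} with $n$ blocks of
length $\tau$ and level $s$, and one block of length $\tau'$ and level $-1$. By
Lemma~\ref{lem:first}, the contribution of the last block is bounded as
$t\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}{\rm(a)}]
By Lemma~\ref{lem:first} and (\ref{eq:markov}),
$|\Lambda_t(h)|\le C_ht$ for $t\ge1$. Thus $\gamma$ is finite and convex,
$\gamma(1)=0$, and $\gamma(N)\le E_N$.

Let $f$ be a bounded function with compact support in $\RR^{2N}$. Then
$|f|\le\varphi^{\otimes N}$ for some $\varphi$, and so
$\langle f,Q_tf\rangle\le\EE Z_t(\varphi,\varphi)^N$. By Lemma~\ref{lem:test},
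the spectral measure of $f$ for $-H_N$ is supported in $(-\infty,\gamma(N)]$.
Such $f$ are dense, hence $\gamma(N)=E_N$.

We next prove that
\begin{equation}\label{eq:dual}
\lim_{t\to\infty}\Lambda_t(h)/t=\gamma(h)=\sup_v\,[hv-\bar I(v)],\qquad h>0\,.
\end{equation}
By (\ref{eq:markov}), $\liminf\Lambda_t(h)/t$ is at least the supremum. For the
converse, let $\tau$ be large and $A>0$. Summing over integers $k$, we get
$$
\EE Y_\tau^h\le e^{h-hA\tau}+e^h\sum_{k\ge-A\tau}e^{hk-J_\tau(k)}\,.
$$
By (\ref{eq:markov}), the terms of the sum with $k>A\tau$ add up to at most
$2e^{\Lambda_\tau(h+1)-A\tau}$. If $A=A(h)$ is large, then these terms and the
term $e^{h-hA\tau}$ account for at most half of $\EE Y^h_\tau$. So there is $k$
with $|k|\le A\tau$ and
$$
hk-J_\tau(k)\ge\Lambda_\tau(h)-C_h\log\tau\,.
$$
In particular $J_\tau(k)\le C_h\tau$. We apply Corollary~\ref{cor:iter} with
$a=\tau^{-1/2}$, for which $d(\tau,k)\le C_h\sqrt\tau$. It shows that the
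supremum in (\ref{eq:dual}) is at least
$(\Lambda_\tau(h)-C_h\sqrt\tau)/(\tau+\delta)$. Letting $\tau\to\infty$ we
obtain (\ref{eq:dual}).

By (\ref{eq:FS}), $\gamma(N)/N\to\infty$. Together with (\ref{eq:dual}) and
monotonicity, this shows that $\bar I$ is finite everywhere. Let
$v_1,v_2\in\RR$ and $0<\lambda<1$. We use Lemma~\ref{lem:sub} with
$a=t^{-1/2}$, $\tau_1=\lambda(t-\delta)$, $\tau_2=(1-\lambda)(t-\delta)$ and
$s_i=v_i\tau_i$. Then $d_i=O(\sqrt t)$, and so
$$
\bar I(v)\le\lambda\bar I(v_1)+(1-\lambda)\bar I(v_2)\qquad\mbox{for }\
v<\lambda v_1+(1-\lambda)v_2\,.
$$
It follows that the left-continuous version of $\bar I$ is convex. Being
finite, it is continuous, and so it equals $\bar I$.

Since $\bar I$ is nondecreasing, its convex conjugate is infinite on
$(-\infty,0)$. On $(0,\infty)$ the conjugate equals $\gamma$, and at $0$ it
equals $\gamma(0+)$, being convex and lower semicontinuous. By convex duality,
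$\bar I=I$. On the other hand, $\liminf J_t(vt)/t\ge I(v)$ by
(\ref{eq:markov}). This proves both limits for $Y_t$. They pass to
$Z_t(\varphi,\psi)$ by Lemma~\ref{lem:test} and the continuity of $I$.
\end{proof}

We can now find the growth of $I$. As $\gamma$ is nondecreasing on
$[1,\infty)$, (\ref{eq:FS}) gives $\log\gamma(h)\sim h/\kappa$. By convexity,
$\gamma\ge-E_2$ on $(0,\infty)$. Let $0<\eps<1$ and $v\to\infty$. For
$h=(1-\eps)\kappa\log v$ we have $\gamma(h)=o(v)$, while $\gamma(h)\ge hv$ for
all $h\ge(1+\eps)\kappa\log v$. Therefore
\begin{equation}\label{eq:Igrowth}
I(v)\sim\kappa v\log v\,.
\end{equation}
The slope of $I$ on $[v/2,3v/2]$ lies between $0$ and $2I(2v)/v$. So for large
$v$,
\begin{equation}\label{eq:lip}
|I(v')-I(v)|\le C|v'-v|\log v,\qquad|v'-v|\le v/2\,.
\end{equation}

\section{Estimate from above}\label{sec:above}

To treat a fixed time we need to know that the rate $\gamma(h)$ is already
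visible in one short block. So we bound the flow from above by its blocks.

\begin{lem}\label{lem:mom}
Let $h\ge2$, $N=\lceil h\rceil$, $0<a\le1/(4h)$ and $\tau\ge\delta(N,a)$. Then
$$
\tau\gamma(h)\le\Lambda_\tau(h)+4ah\,\Lambda_\tau(h+1)+C(h^3/a+a\tau)\,.
$$
\end{lem}

\begin{proof}
Let $\delta=\delta(N,a)$ and $r=\sqrt\delta$. We consider $X_\nu$ for $n$
blocks of length $\tau$ and a fixed $\varphi=\psi\le1_{B_1}$. Tile the plane by
translates of $B_r$, and let $\bar g(A,A')$ be the supremum of $g_\tau(y-x)$
over $x\in A$, $y\in A'$. Since $\tau\ge r^2$, for every tile $A$ we have
\begin{equation}\label{eq:sums}
\sum_{A'}\bar g(A,A')\le C/\delta,\qquad
\sum_{A'}e^{-\operatorname{dist}(A,A')^2/(2\delta)}\le C\,.
\end{equation}
For a sequence of tiles $\mathbf A=(A_1,A_1',\dots,A_n,A_n')$ let
$\zeta^{(i)}$ be the restriction of $Z_i/g_\tau$ to $A_i\times A_i'$. Define
$X(\mathbf A)$ from these measures as $X$ was defined in the proof of
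Lemma~\ref{lem:sub}. Then
$$
X_\nu\le\sum_{\mathbf A}X(\mathbf A)\prod_{i=1}^n\bar g(A_i,A_i'),
$$
where $A_1$ runs over the at most $C/\delta$ tiles that meet $B_1$. The mean of
$N$ points of a tile lies in that tile. So, by (\ref{eq:gap}),
$$
\EE\big(X(\mathbf A)^N\,|\,\mathcal F\big)^{1/N}\le\prod_{i=1}^nM_i^{1/N}
\prod_{i=1}^{n-1}e^{CN^2/a}e^{-\operatorname{dist}(A_i',A_{i+1})^2/(2\delta)}\,.
$$
As $h\le N$, we have
$\EE X(\mathbf A)^h\le\EE\big[\EE(X(\mathbf A)^N|\mathcal F)^{h/N}\big]$. The
$M_i$ are independent copies of $M$. Minkowski's inequality and (\ref{eq:sums})
now give
$$
\EE X_\nu^h\le e^{C(n+1)h^3/a}\big(\EE M^{h/N}\big)^n\,.
$$
By Lemma~\ref{lem:CK} and Fatou's lemma, the same bound holds for
$\EE Z_t(\varphi,\varphi)^h$, where $t=n\tau+(n-1)\delta$. We let $n\to\infty$
and use Theorem~\ref{th:2}(a) and $\gamma(h)\ge0$. This yields
$$
\tau\gamma(h)\le Ch^3/a+\log\EE M^{h/N}\,.
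$$
Let $p=2ah/N$, so that $p\le2a\le1/4$. By Lemma~\ref{lem:energy} and H\"older's
inequality,
$$
\EE M^{h/N}\le N^4\,\EE\big[m^{h-2p}R^p\big]
\le N^4\big(\EE m^{h'}\big)^{1-p}e^{Cp(1+\tau)},\qquad h'=\frac{h-2p}{1-p}\,.
$$
Here $h\le h'\le h+4ah\le h+1$, and we may take $m\le Y_\tau$. By convexity,
$$
(1-p)\log\EE m^{h'}\le\Lambda_\tau(h')
\le\Lambda_\tau(h)+4ah\,\Lambda_\tau(h+1)\,.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}{\rm(b)}]
Let $0<\eps\le1/20$, $t\ge t_0$ and $v=s/t\ge v_0$. Constants may now depend on
$\eps$ and $t_0$. By increasing $v_0$ we make both $v$ and $s$ as large as we
need. Note that $t\le s$ and $v\le s/t_0$. We will prove that
\begin{equation}\label{eq:goal}
-Cs^{1/2}\log^2s\le J_t(s)-tI(v)\le Cs^{2/3+5\eps}\,.
\end{equation}
This suffices. Indeed, Lemma~\ref{lem:test} shifts $s$ by $O(\log s)$, which
changes $tI(s/t)$ by $O(\log^2s)$ in view of (\ref{eq:lip}). The term
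$e^{-\rho}\le e^{-s^2}$ in that lemma is negligible by (\ref{eq:Igrowth}).

For the first inequality in (\ref{eq:goal}) we may assume that
$J_t(s)\le tI(v)\le Cs\log s$. We apply Corollary~\ref{cor:iter} with $\tau=t$
and $a=s^{-1/2}$. Then $1\le d\le Cs^{1/2}\log s$ and
$\delta\le e^{-\sqrt s}$, so $(s-d)/(t+\delta)>v-2d/t\ge v/2$. By
(\ref{eq:lip}),
$$
J_t(s)+d\ge tI(v-2d/t)\ge tI(v)-Cd\log s\,.
$$

For the second inequality we put
$$
n=\lceil s^{1/3}\rceil,\qquad a=s^{-1/3},\qquad L=s^{2/3+3\eps},\qquad
D=s^{1/3+4\eps},
$$
and $H=\lceil(1+\eps)\kappa\log v\rceil$. Let $\delta=\delta(2,a)$ and define
$\tau$ by $n\tau+(n-1)\delta=t$. Since $\delta\le\exp(-s^{1/3})$, we have
$t/2\le n\tau\le t$, $\tau\ge\delta$ and $s^{2/3}/4\le\tau v\le s^{2/3}$. By
(\ref{eq:FS}),
$$
E_H\ge v^{1+\eps/2},\qquad E_{H+1}\le v^{1+2\eps}\,.
$$
Lemma~\ref{lem:first} gives $\Lambda_\tau(H+1)\le L$. Then
Lemma~\ref{lem:mom} gives
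\begin{equation}\label{eq:block}
\Lambda_\tau(h)\ge\tau\gamma(h)-D/2,\qquad2\le h\le H\,.
\end{equation}

We next extract useful levels from these moments. Let $\mathcal K$ be the set
of integers $k\in[-1,L]$ such that $J_\tau(k)\le HL$, and let
$$
\Phi(h)=\max_{k\in\mathcal K}\,[hk-J_\tau(k)],\qquad h\in\RR\,.
$$
By Lemma~\ref{lem:first}, $-1\in\mathcal K$ and
\begin{equation}\label{eq:triv}
\Phi(h)\ge-h-C(1+\tau),\qquad h\in\RR\,.
\end{equation}
Let $2\le h\le H$. We have
$\EE Y_\tau^h\le1+e^h\sum_{k\ge0}e^{hk-J_\tau(k)}$. For $k>L$ the exponent is
at most $L-k$, by (\ref{eq:markov}) used with $H+1$. For $0\le k\le L$ it is
negative, unless $k\in\mathcal K$. Thus
$\EE Y^h_\tau\le CLe^He^{\max(\Phi(h),0)}$, and by (\ref{eq:block}),
$$
\max(\Phi(h),0)\ge\tau\gamma(h)-D\,.
$$
If $\tau\gamma(h)\le D$, then $\tau\le D/E_2$ and we use (\ref{eq:triv}). In
either case,
\begin{equation}\label{eq:Phi}
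\Phi(h)\ge\tau\gamma(h)-CD,\qquad2\le h\le H\,.
\end{equation}

Let $u=s/n+D$ and $v'=u/\tau$. Then
$$
0\le v'-v=\frac{nD+v(n-1)\delta}{n\tau}\le\frac{4nD}t\le\frac v2\,.
$$
We claim that
\begin{equation}\label{eq:conj}
\Phi^*(u):=\sup_{h\in\RR}\,[hu-\Phi(h)]\le\tau I(v')+CD\,.
\end{equation}
For $2\le h\le H$ the bound follows from (\ref{eq:Phi}). For $h\le2$,
(\ref{eq:triv}) and (\ref{eq:Igrowth}) give $hu-\Phi(h)\le3u\le\tau I(v')$.
Finally, the function $hu-\Phi(h)$ is concave, it is nonnegative at $h=0$, and
at $h=H$ it is at most
$$
\tau\big(2Hv-v^{1+\eps/2}\big)+CD\le-\tau v+CD<0\,.
$$
So it is negative for all $h\ge H$, and (\ref{eq:conj}) is proved.

The function $\Phi^*$ is the lower convex envelope of the points
$(k,J_\tau(k))$, $k\in\mathcal K$, and it is finite at $u$. Hence there are
$k_1\le k_2$ in $\mathcal K$ and $\lambda\in[0,1]$ such that
$$
\lambda k_1+(1-\lambda)k_2=u,\qquad
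\lambda J_\tau(k_1)+(1-\lambda)J_\tau(k_2)=\Phi^*(u)\,.
$$
We apply Lemma~\ref{lem:sub} to $n$ blocks of length $\tau$. We give the level
$k_1$ to $\lfloor\lambda n\rfloor$ of them and the level $k_2$ to the others.
Then $d_i\le C(a^{-1}+aHL)\le D$, and so $\sum(s_i-d_i)\ge nu-nD=s$. By
(\ref{eq:conj}) and (\ref{eq:lip}),
$$
J_t(s)\le n\Phi^*(u)+HL+nD\le tI(v')+CnD\le tI(v)+CnD\log s\,.
$$
As $nD\le2s^{2/3+4\eps}$, this completes the proof of (\ref{eq:goal}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
We use Theorem~\ref{th:2}(b) with $t_0=t$. By (\ref{eq:Igrowth}),
$tI(s/t)\sim\kappa s\log s$ as $s\to\infty$.
\end{proof}

\section{High peaks}\label{sec:peaks}

Let $\varphi_z=\varphi(\cdot-z)$. In dimension one the logarithm of the
solution of the stochastic heat equation reaches the height of order
$(\log R)^{2/3}$ within distance $R$ of the origin \cite{CJK,Ch}. The
localization argument of those papers, combined with Theorem~\ref{th:1}, gives
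the following law for the critical flow.

\begin{cor}
For every $t>0$, almost surely,
$$
\lim_{R\to\infty}\frac{\log\log R}{\log R}\,
\sup_{|z|\le R}\log Z_t(\varphi_z,1)=\frac2\kappa\,.
$$
\end{cor}

\begin{proof}
Let $s=p\log R/\log\log R$ with $p>0$, so that $s\log s\sim p\log R$. By
monotonicity it suffices to consider $R=2,4,8,\dots$. Constants may depend on
$t$ and $\varphi$.

There is a test function $\tilde\varphi$ such that
$\varphi_z\le\tilde\varphi_{z'}$ whenever $|z-z'|\le1$. By the union bound over
lattice points $z'$ and Theorem~\ref{th:1}, the supremum exceeds $s$ with
probability at most $R^{2-\kappa p+o(1)}$. This is summable if $p>2/\kappa$.

Let $p<2/\kappa$ and $\rho=\log R$. Choose points $z_1,\dots,z_n$ with
$|z_i|\le R$, at mutual distances at least $3\rho$, where
$n\ge cR^2/\rho^2$. Let $U_i=Z^\ell_t(\varphi_{z_i},\varphi_{z_i})$, and let
$V_i\le U_i$ be the part of its Feynman--Kac integral over the paths that stay
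within distance $\rho$ of $z_i$. For large $\ell$ the $V_i$ are independent and
identically distributed, and $\EE(U_i-V_i)\le Ce^{-c\rho^2}$. Hence
$$
\PP\big(\max U_i<e^s\big)\le\big(1-\PP(V_1\ge e^s)\big)^n
\le\exp\Big(-n\big[\PP(U_1>2e^s)-Ce^{-c\rho^2}\big]\Big).
$$
The events $\{\max U_i<e^s\}$ and $\{U_1>2e^s\}$ are given by open conditions,
so by (F1) the bound passes to the limit $\ell\to\infty$. By
Theorem~\ref{th:1}, it then equals $\exp(-R^{2-\kappa p+o(1)})$, which is
summable. We conclude by the Borel--Cantelli lemma and
$Z_t(\varphi_z,\varphi_z)\le CZ_t(\varphi_z,1)$.
\end{proof}

\section{Further discussion}\label{sec:fd}

We have no formula for $\gamma$ between the integers, and so none for $I$.
However, the monotonicity of $\gamma$ on $[1,\infty)$ and the bound
$\gamma\ge-E_2$ give, with $E_1=0$,
$$
\max_{N\ge1}\,[Nv-E_N]\le I(v)\le v+\max_{N\ge1}\,[Nv-E_N],\qquad v\ge E_2\,.
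$$
By Theorem~\ref{th:2}(b), the binding energies thus determine the logarithm of
the tail up to $O(s)$. Any refinement of (\ref{eq:FS}) will transfer to the
tail through this inequality. The maximum is attained at
$N\sim\kappa\log v$. Heuristically, the flow reaches the value $e^s$ in time
$t$ by supporting a bound cluster of about $\kappa\log(s/t)$ replicas. We have
not proved a statement of this kind about the conditioned flow.

The theorem of Frank and Seiringer is the only source of the constant $\kappa$
in our argument. Theorem~\ref{th:2}(a) uses only that $E_N/N\to\infty$.
Theorem~\ref{th:kernel} is far from optimal in $N$, but this is harmless: we
use $N=O(\log s)$ particles, while each block carries a power of $s$.

The exponent $2/3$ balances the cost of the $n$ gaps, roughly $\sqrt{ns}$,
against the rounding error of one block, roughly $s/n$. We do not claim that it
is optimal. Replacing the powers in $w$ by logarithms, on time intervals that
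do not shrink with the weight, would be a natural way to lower it.

\begin{thebibliography}{99}

\bibitem{BTZ}
Q.~Berger, N.~Turchi, and N.~Zygouras.
Fractional moments of the Stochastic Heat Flow and 2D directed polymers.
arXiv:2608.13359, 2026.

\bibitem{BHJ}
K.~Bogdan, W.~Hansen, and T.~Jakubowski.
Time-dependent Schr\"odinger perturbations of transition densities.
{\em Studia Math.}, 189:235--254, 2008.

\bibitem{CSZ}
F.~Caravenna, R.~Sun, and N.~Zygouras.
The critical 2d Stochastic Heat Flow.
{\em Invent. Math.}, 233:325--460, 2023.

\bibitem{Ch}
X.~Chen.
Spatial asymptotics for the parabolic Anderson models with generalized
time-space Gaussian noise.
{\em Ann. Probab.}, 44:1535--1598, 2016.

\bibitem{CM}
J.~Clark and B.~Mian.
Continuum polymer measures corresponding to the critical 2d stochastic heat
flow. arXiv:2409.01510, 2024.

\bibitem{CJK}
D.~Conus, M.~Joseph, and D.~Khoshnevisan.
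On the chaotic character of the stochastic heat equation, before the onset of
intermittency.
{\em Ann. Probab.}, 41:2225--2260, 2013.

\bibitem{CG}
I.~Corwin and P.~Ghosal.
KPZ equation tails for general initial data.
{\em Electron. J. Probab.}, 25, 2020.

\bibitem{DT}
S.~Das and L.-C. Tsai.
Fractional moments of the stochastic heat equation.
{\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 57:778--799, 2021.

\bibitem{DFT}
G.~F. Dell'Antonio, R.~Figari, and A.~Teta.
Hamiltonians for systems of $N$ particles interacting through point
interactions.
{\em Ann. Inst. H. Poincar\'e Phys. Th\'eor.}, 60:253--290, 1994.

\bibitem{FS}
R.~L. Frank and R.~Seiringer.
Large particle number asymptotics for point-interacting bosons in the plane.
arXiv:2611.06669, 2026.

\bibitem{GN}
S.~Ganguly and K.~Nam.
Sharp moment and upper tail asymptotics for the critical 2d Stochastic Heat
Flow. arXiv:2507.22029, 2025.

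\bibitem{GS}
N.~Georgiou and T.~Sepp\"al\"ainen.
Large deviation rate functions for the partition function in a log-gamma
distributed random potential.
{\em Ann. Probab.}, 41:4248--4286, 2013.

\bibitem{GH}
M.~Griesemer and M.~Hofacker.
From short-range to contact interactions in two-dimensional many-body quantum
systems.
{\em Ann. Henri Poincar\'e}, 23:2769--2818, 2022.

\bibitem{GQT}
Y.~Gu, J.~Quastel, and L.-C. Tsai.
Moments of the 2D SHE at criticality.
{\em Probab. Math. Phys.}, 2:179--219, 2021.

\bibitem{HS}
H.-W. Hammer and D.~T. Son.
Universal properties of two-dimensional boson droplets.
{\em Phys. Rev. Lett.}, 93:250408, 2004.

\bibitem{LW}
X.-M. Li and T.-C. Wang.
Near-optimal bounds for the critical 2d SHF and the delta-Bose gas.
arXiv:2611.03191, 2026.

\bibitem{LX}
Z.~Liu and Z.~Xie.
Moments comparison inequalities for critical 2d Stochastic Heat Flow, polymers
and GMC. arXiv:2609.12820, 2026.

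\bibitem{MS}
P.~D. Milman and Yu.~A. Semenov.
Global heat kernel bounds via desingularizing weights.
{\em J. Funct. Anal.}, 212:373--398, 2004.

\bibitem{R}
S.~G. Rajeev.
Bound states in models of asymptotic freedom.
arXiv:hep-th/9902025, 1999.

\bibitem{T}
L.-C. Tsai.
Stochastic heat flow by moments.
arXiv:2410.14657, 2024.

\bibitem{WN}
Weak noise large deviations of the 2d stochastic heat equation.
Preprint, arXiv:2612.36338, 2026.

\end{thebibliography}

\end{document}
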